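\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\p}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sub}{\mathcal S}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp Gagliardo--Nirenberg inequalities for K\"ahler manifolds]{On sharp Gagliardo--Nirenberg inequalities for K\"ahler manifolds of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

Comparison geometry for K\"ahler manifolds takes the complex projective space as its positively curved model. Under a lower bound on the bisectional curvature, the Laplacian of the distance function and the volume of balls can be compared with those of $\p^n$, see \cite{LW}. Much less survives for a compact K\"ahler manifold $(X,g)$ of complex dimension $n\geq2$ which only satisfies
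\begin{equation}\label{E:Ric}
\Ric\geq(n+1)\,g,
\end{equation}
the normalization being that of the Fubini--Study metric. The Laplacian comparison and the diameter comparison both fail already on $\p^1\times\p^1$, see \cite[Proposition 1.4 and Remark 4.4]{XZ}.
\smallskip

Some global invariants are nevertheless extremal on $\p^n$ under \eqref{E:Ric}. This is classical for the first eigenvalue of the Laplacian \cite{Lich}. For the volume it is a theorem of Zhang \cite{Z}, which followed work of Berman--Berndtsson \cite{BB} and Fujita \cite{F} on K\"ahler--Einstein manifolds. Xiao and Zhou \cite{XZ} have recently found another proof based on a Green function. Lyu and Zhang \cite{LZ} have proved a quantized version: a K-semistable Fano manifold has no more sections of $-mK_X$ than $\p^n$, for every $m\geq1$.

In Riemannian geometry the eigenvalue and volume comparisons with the sphere belong to a family of sharp Sobolev type inequalities, see \cite{BV}. Baudoin and Munteanu \cite{BM} showed that the constants improve in the K\"ahler case, and further improvements are given in \cite{C} and \cite{CWW}. These works concern inequalities which become equalities for constant functions.
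\smallskip

Two problems remain. The first is to find nonlinear inequalities of Sobolev type which hold under \eqref{E:Ric} alone, which are attained on $\p^n$ by non-constant functions, and which characterize $\p^n$. The second is to find the best constant in the mean value inequality for subsolutions of the Laplace equation under \eqref{E:Ric}, and with it the best pointwise bound for holomorphic sections of Hermitian vector bundles. We have not seen them stated as formal conjectures, but as far as we know neither has been solved for any $n\geq 2$. We solve both here for integer exponents.

Let $\mu$ be the Riemannian measure normalized to have mass one, let $\Delta$ be half the Laplace--Beltrami operator and let $|\partial y|^2=\frac12|\nabla y|^2$. Our main result, Theorem \ref{T:GN}, asserts that under \eqref{E:Ric} one has
\begin{equation}\label{E:GN}
\int_X y^{k-2}|\partial y|^2d\mu\;\geq\;\Big(1+\frac{2n}{k}\Big)\int_Xy^kd\mu-\binom{n+k-1}{n}^{\frac1{k-1}}\Big(\int_Xy^{k-1}d\mu\Big)^{\frac{k}{k-1}}
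\end{equation}
for every integer $k\geq2$ and every function $y\geq0$. Equality holds on $\p^n$ for $y=|z_0|^2/|z|^2$, whatever $k$ is. The case $k=2$ is the eigenvalue estimate, and Zhang's volume bound is recovered as $k\to\infty$. For each $k\geq3$ the last constant in \eqref{E:GN} can be lowered unless $X$ is $\p^n$ with the Fubini--Study metric, see Theorem \ref{T:rigidGN}.

In Theorem \ref{T:mean} we deduce that every function with $\Delta u\geq-n$ satisfies
\begin{equation}\label{E:mean}
\sup_Xe^{ku}\leq\binom{n+k}{n}\int_Xe^{ku}d\mu
\end{equation}
for all integers $k\geq1$, together with sharp reverse H\"older inequalities. Only the trace of $\partial\bar\partial u$ is assumed to be bounded below. The estimate therefore applies to every Hermitian holomorphic vector bundle with mean curvature at most $nk$, and bounds its Bergman kernel at every point by that of $\OO_{\p^n}(k)$, see Corollary \ref{C:bergman}. Equality at a single point forces $X=\p^n$. Some restriction on $k$ is necessary, since \eqref{E:mean} is false for small real $k>0$ as soon as $n\geq2$.
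\smallskip

The closest antecedents of these results concern the model spaces. On the round $2$-sphere, Bodmann \cite{Bo} obtained norm inequalities for holomorphic sections between the same pairs of exponents, by rearrangement and the study of a radial equation. The idea of combining a sharp functional inequality with an identity for the Dirichlet integral of a holomorphic function is due to Carlen \cite{Ca}. For sections of $\OO_{\p^n}(k)$, the reverse H\"older inequalities are contained in the theorem of Lieb and Solovej \cite{LS}.

No symmetry is available in our setting. We apply Bochner formulas to the solutions of the Euler--Lagrange equation, as in \cite{BV}, and we treat the two parts of the complex Hessian separately, as in \cite{BM} and \cite{XZ}. This method is usually employed to show that solutions are constant, which is false here. We use it instead to show that an extremal function for the exponent $k$ is a good test function for the exponent $k-1$. The proof of \eqref{E:GN} is then an induction on $k$, starting from the eigenvalue estimate.
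\smallskip

Section \ref{S:prel} fixes the notation and recalls the facts that we use. The integral estimate for solutions is proved in Section \ref{S:bochner} and the induction is carried out in Section \ref{S:GN}. Section \ref{S:mean} contains the applications to subsolutions and to vector bundles, together with an example limiting the range of exponents. The extremal cases are classified in Section \ref{S:class}.

\section{Preliminaries and notation}\label{S:prel}

Throughout the paper $(X,g)$ is a compact connected K\"ahler manifold of complex dimension $n\geq1$ satisfying \eqref{E:Ric}. We write $dV$ for its Riemannian measure and $d\mu=dV/\Vol(X)$. Integrals are taken over $X$ with respect to $\mu$ unless another measure is indicated. We set
$$b_k=\binom{n+k}{n},\qquad\text{so that}\qquad b_k=\frac{n+k}{k}\,b_{k-1}.$$

Subscripts $i,j,\bar i,\bar j$ denote covariant derivatives in a unitary frame of $T^{1,0}X$, and repeated indices are summed. For a real function $y$ we have $\Delta y=y_{i\bar i}$ and $|\partial y|^2=y_iy_{\bar i}$, and the commutation rules are
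\begin{equation}\label{E:comm}
y_{\bar ij\bar j}=(\Delta y)_{\bar i},\qquad y_{\bar i\bar jj}=(\Delta y)_{\bar i}+R_{j\bar i}\,y_{\bar j}.
\end{equation}
Condition \eqref{E:Ric} gives $R_{j\bar i}\,y_iy_{\bar j}\geq(n+1)|\partial y|^2$.

The space $\p^n$ always carries the Fubini--Study metric with $\Ric=(n+1)g$, and ``$X=\p^n$'' means that $X$ is holomorphically isometric to it. For $a\in\p^n$ let
$$y_a(z)=\frac{|(z,a)|^2}{|z|^2|a|^2}.$$
This function attains its maximum $1$ only at $a$. On the affine chart $\{y_a>0\}$ one has $(\log y_a)_{i\bar j}=-\delta_{ij}$ and $|\partial y_a|^2=y_a(1-y_a)$. Moreover
\begin{equation}\label{E:model}
\int_{\p^n}y_a^k=\frac1{b_k},\qquad\int_{\p^n}y_a^{k-2}|\partial y_a|^2=\frac1{b_{k-1}}-\frac1{b_k}=\frac{n}{k\,b_k}.
\end{equation}

We shall use two known consequences of \eqref{E:Ric}. The first is the estimate $\lambda_1(-\Delta)\geq n+1$ of Lichnerowicz \cite{Lich}, that is
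\begin{equation}\label{E:lich}
\int|\partial y|^2\geq(n+1)\Big(\int y^2-\Big(\int y\Big)^2\Big)\qquad\text{for }y\in W^{1,2}(X).
\end{equation}
The second is needed only in Section \ref{S:class}.

\begin{thm}[{\cite[Theorem 1.1]{Z}}, see also {\cite[Corollary 0.2]{XZ}}]\label{T:zhang}
One has $\Vol(X)\leq(2\pi)^n/n!$, with equality if and only if $X=\p^n$.
\end{thm}

Let $\Sub(X)$ be the set of functions $u\in L^1(X)$ such that $\Delta u\geq-n$ in the sense of distributions. Locally such a function is the sum of a subharmonic function and a smooth one. We always take its canonical upper semicontinuous representative, whose maximum is the essential supremum of $u$.

For $u\in\Sub(X)$ and $t>0$ let $u_t=e^{t\Delta}u$. This is a smooth element of $\Sub(X)$, and $u_t\to u$ in $L^1$ as $t\to0$. From $\partial_tu_t\geq-n$ and from Jensen's inequality we get, for $k>0$,
\begin{equation}\label{E:heat}
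\sup u_t\geq\sup u-nt,\qquad\int e^{ku_t}\leq\int e^{ku}.
\end{equation}
If $p_t(x,\cdot)$ is the kernel of $e^{t\Delta}$ with respect to $dV$, the short time asymptotics of the heat kernel (see \cite[Chapter VI]{Ch}) give
\begin{equation}\label{E:entropy}
\int_Xp_t(x,\cdot)\log p_t(x,\cdot)\,dV=-n\log(2\pi et)+o(1)\qquad(t\to0),
\end{equation}
uniformly in $x$.

\begin{lemma}\label{L:log}
Let $y\geq0$ be continuous and not identically zero. Suppose that on the open set $\{y>0\}$ it is smooth and satisfies $\Delta\log y\geq-n$. Then $\log y\in\Sub(X)$.
\end{lemma}
\begin{proof}
The function $\max(\log y,-c)$ belongs to $\Sub(X)$, because locally it is either constant or the maximum of two subsolutions. For large $c$ its supremum does not depend on $c$. The Green function of $X$ is bounded below, so $\sup u-\int u$ is bounded on $\Sub(X)$. The conclusion follows by monotone convergence as $c\to+\infty$.
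\end{proof}

\section{An integral estimate for the Euler--Lagrange equation}\label{S:bochner}

In this section $k\geq3$ is fixed, $m=k-2$, and $y$ is a smooth positive function on $X$. We put
$$P=\frac{|\partial y|^2}{y},\qquad L=\Delta y+\frac m2P,\qquad\av F=\int y^mF.$$
Observe that $(y^my_i)_{\bar i}=y^m(\Delta y+mP)$. Integration by parts gives $\av{\Delta y}=-m\av P$ and $\av{y\Delta y}=-(m+1)\av{yP}$, hence
\begin{equation}\label{E:parts}
\av L=-\frac m2\av P,\qquad\av{yL}=-\frac k2\av{yP}.
\end{equation}

The following lemma expresses the positivity of the squared norms of two tensors, both of which vanish for $y=y_a$ on $\p^n$.

\begin{lemma}\label{L:bochner}
Every smooth positive function $y$ satisfies
\begin{equation}\label{E:bochner}
2\av{L(\Delta y+mP)}\geq\frac2k\av{L^2}+\frac m2\av{P^2}+(n+1+2m)\av{yP}-\frac{mn}{k}\av{y^2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $Z=y_{j\bar i}\,y_iy_{\bar j}/y$, which is real, and let
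$$T=-\int y^my_i(\Delta y)_{\bar i}=\av{(\Delta y+mP)\Delta y}.$$
Integrating by parts and using \eqref{E:comm}, we find
\begin{align}
\av{|y_{i\bar j}|^2}&=-\int y_i\,(y^my_{\bar ij})_{\bar j}=T-m\av Z,\label{E:herm}\\
\av{|y_{ij}|^2}&=-\int y_i\,(y^my_{\bar i\bar j})_{j}=T-\av{R_{j\bar i}\,y_iy_{\bar j}}-m\int y^{m-1}y_iy_jy_{\bar i\bar j}.\label{E:pure}
\end{align}
Now $y_iy_jy_{\bar i\bar j}=y_i(|\partial y|^2)_{\bar i}-yZ$, and
$$\int y^{m-1}y_i(|\partial y|^2)_{\bar i}=-\av{(\Delta y+(m-1)P)P}.$$
Thus \eqref{E:pure} and \eqref{E:Ric} yield
\begin{equation}\label{E:first}
0\leq T+m\av{(\Delta y+(m-1)P)P}+m\av Z-(n+1)\av{yP}.
\end{equation}

Next consider the Hermitian tensor $H_{i\bar j}=y_{i\bar j}-y_iy_{\bar j}/y+y\,\delta_{ij}$. Its squared norm is
$$|H|^2=|y_{i\bar j}|^2-2Z+P^2+2y(\Delta y-P)+ny^2.$$
Since $\av{y(\Delta y-P)}=-k\av{yP}$, formula \eqref{E:herm} gives
\begin{equation}\label{E:second}
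0\leq\av{|H|^2}=T-k\av Z+\av{P^2}-2k\av{yP}+n\av{y^2}.
\end{equation}
We add $k$ times \eqref{E:first} to $m$ times \eqref{E:second}. The terms in $Z$ cancel and we obtain
\begin{multline*}
\big\langle(2m+2)(\Delta y)^2+m(3m+4)P\Delta y+m(m^2+m-1)P^2\big\rangle\\
\geq k(n+1+2m)\av{yP}-mn\av{y^2}.
\end{multline*}
The quadratic form on the left is equal to $2kL(\Delta y+mP)-2L^2-\frac{km}2P^2$. Dividing by $k$ we get \eqref{E:bochner}.
\end{proof}

Let $\lambda=n+\frac k2$. After a rescaling of $y$, the Euler--Lagrange equation attached to \eqref{E:GN} is $L=\frac k2-\lambda y$. The extremal functions need not be positive, as $y_a$ shows, so we allow a perturbation of this equation. The estimate is best expressed in terms of
$$Q=P+y,$$
which is identically $1$ for $y=y_a$.

\begin{prop}\label{P:key}
Let $\rho:(0,\infty)\to[0,\infty)$ be smooth and non-increasing, and let $y$ be a smooth positive solution of
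\begin{equation}\label{E:EL}
\Delta y+\frac m2P=\frac k2-\lambda y-\rho(y).
\end{equation}
Then, writing $\rho$ for $\rho(y)$,
\begin{align}
(n+k-1)\av y&=\frac k2\av1+\frac m2\av Q-\av\rho,\label{E:linear}\\
\av{Q^2}&\leq\av Q+\frac2m\av\rho.\label{E:Q}
\end{align}
\end{prop}
\begin{proof}
Substituting \eqref{E:EL} in \eqref{E:parts}, we have
$$\frac m2\av P=\lambda\av y-\frac k2\av1+\av\rho,\qquad\frac k2\av{yP}=\lambda\av{y^2}-\frac k2\av y+\av{y\rho}.$$
The first identity is \eqref{E:linear}, because $\lambda+\frac m2=n+k-1$. The second one implies
\begin{equation}\label{E:a}
\frac{2n}k\av{y^2}\leq\av{yP}+\av y-\av{y^2}.
\end{equation}
Since $L$ is a function of $y$ and $\rho'\leq0$, an integration by parts gives
\begin{equation}\label{E:b}
\av{L(\Delta y+mP)}=\int L\,(y^my_i)_{\bar i}=\av{(\lambda+\rho'(y))\,yP}\leq\lambda\av{yP}.
\end{equation}
Finally $L^2=L(\frac k2-\lambda y)-L\rho$ and $L\leq\frac k2$, so that \eqref{E:parts} gives
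\begin{equation}\label{E:c}
\frac2k\av{L^2}\geq-\frac m2\av P+\lambda\av{yP}-\av\rho.
\end{equation}
We insert \eqref{E:a}, \eqref{E:b} and \eqref{E:c} in \eqref{E:bochner}. As $n+1+2m-\lambda=\frac{3m}2$, the result is
$$\av\rho\geq\frac m2\big\langle3yP-P+P^2-(yP+y-y^2)\big\rangle=\frac m2\av{Q^2-Q}.\qedhere$$
\end{proof}

\section{Bound for the Gagliardo--Nirenberg constants}\label{S:GN}

For an integer $k\geq2$ and a function $y\geq0$ such that $f=y^{k/2}\in W^{1,2}(X)$, define
$$J_k(y)=\Big(1+\frac{2n}k\Big)\int y^k-\int y^{k-2}|\partial y|^2=\Big(1+\frac{2n}k\Big)\int f^2-\frac4{k^2}\int|\partial f|^2.$$
The last expression gives the meaning of $J_k(y)$ when $y$ has zeros. We denote it by $\mathcal J_k(f)$, for any real $f\in W^{1,2}(X)$. With $\alpha=2-\frac2k$, let
$$\Lambda_k(X)=\sup\Big\{J_k(y)\;\Big|\;\int y^{k-1}=1\Big\}=\sup\Big\{\mathcal J_k(f)\;\Big|\;\int|f|^\alpha=1\Big\}.$$
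This number is positive, as one sees by taking $y=1$. It is finite because the compactness of the embedding $W^{1,2}\subset L^2$ gives, for every $\epsilon>0$,
\begin{equation}\label{E:ehrling}
\int f^2\leq\epsilon\int|\partial f|^2+C_\epsilon\Big(\int|f|^\alpha\Big)^{2/\alpha}.
\end{equation}

We first show that $\Lambda_k(X)$ is computed by solutions of \eqref{E:EL}.

\begin{lemma}\label{L:approx}
Let $k\geq3$. For $0<\eta<1$ there exist a function $\rho_\eta$ as in Proposition \ref{P:key} and a smooth positive solution $y_\eta$ of \eqref{E:EL} with $\rho=\rho_\eta$ such that, as $\eta\to0$,
$$\int y_\eta^{k-1}\longrightarrow\Lambda_k(X)^{1-k}\qquad\text{and}\qquad\sup_{s>0}s\,\rho_\eta(s)\longrightarrow0.$$
Moreover every sequence $\eta\to0$ has a subsequence along which $y_\eta$ converges uniformly to a function $y\geq0$, the convergence being smooth on compact subsets of $\{y>0\}$.
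\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda_k(X)$, and let $\Lambda_\eta$ be the supremum of $\mathcal J_k(f)$ under the constraint $\int(f^2+\eta^2)^{\alpha/2}\leq1$. From
$$|f|^\alpha\leq(f^2+\eta^2)^{\alpha/2}\leq|f|^\alpha+\eta^\alpha$$
we get $(1-\eta^\alpha)^{2/\alpha}\Lambda\leq\Lambda_\eta\leq\Lambda$. By \eqref{E:ehrling}, the admissible functions with $\mathcal J_k(f)\geq0$ are bounded in $W^{1,2}$, uniformly in $\eta$. Hence the supremum is attained at some $f=f_\eta$, which we may take non-negative. Since $\Lambda_\eta>0$, we have $f\neq0$ and the constraint is an equality. In particular $\int f^\alpha\to1$.

The Lagrange multiplier rule gives a number $\nu=\nu_\eta$ such that
\begin{equation}\label{E:ELf}
\frac4{k^2}\Delta f+\Big(1+\frac{2n}k\Big)f=\nu\,(f^2+\eta^2)^{-1/k}f.
\end{equation}
The factor $(f^2+\eta^2)^{-1/k}$ is a smooth bounded function of $f$. So $f$ is smooth by elliptic regularity, and positive by the strong maximum principle. Multiplying \eqref{E:ELf} by $f$ and integrating, we obtain
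$$\Lambda_\eta=\nu\Big(1-\int\eta^2(f^2+\eta^2)^{-1/k}\Big).$$
The last integral is at most $\eta^\alpha$, so $\nu>0$ and $\nu\to\Lambda$.

Set $y_\eta=f^{2/k}/\nu$ and $\tau=\eta^{2/k}/\nu$. Since $\Delta(y^{k/2})=\frac k2y^{k/2-1}(\Delta y+\frac m2P)$, equation \eqref{E:ELf} becomes \eqref{E:EL} with
$$\rho_\eta(s)=\frac k2\Big(1-\frac{s}{(s^k+\tau^k)^{1/k}}\Big).$$
This function is positive and decreasing. From $(s^k+\tau^k)^{1/k}\leq s+\tau$ we get $s\rho_\eta(s)\leq k\tau/2\to0$. Also $\int y_\eta^{k-1}=\nu^{1-k}\int f^\alpha\to\Lambda^{1-k}$.

For the last assertion, \eqref{E:ELf} gives $|\Delta f_\eta|\leq C(1+f_\eta)$, with $C$ independent of $\eta$ for small $\eta$. By iterating the $L^p$ estimates, the $f_\eta$ are bounded in $W^{2,p}$ for every finite $p$. A subsequence therefore converges in $C^1$. Where the limit is positive, interior estimates for \eqref{E:ELf} give smooth convergence.
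\end{proof}

\begin{thm}\label{T:GN}
Let $X$ be a compact K\"ahler manifold of dimension $n$ with $\Ric\geq(n+1)g$. Then for every integer $k\geq2$,
$$\Lambda_k(X)\leq\Lambda_k(\p^n)=b_{k-1}^{1/(k-1)}.$$
Equivalently, inequality \eqref{E:GN} holds for every $y\geq0$ with $y^{k/2}\in W^{1,2}(X)$, and it is sharp. It is an equality for the functions $y_a$ on $\p^n$.
\end{thm}
\begin{proof}
By \eqref{E:model} we have $J_k(y_a)=(1+\frac nk)/b_k=1/b_{k-1}=\int y_a^{k-1}$, so that $y_a$ gives equality in \eqref{E:GN}. It remains to prove the upper bound, and we argue by induction on $k$. The case $k=2$ is \eqref{E:lich}.

Let $k\geq3$ and assume the bound for $k-1$. We use the notation of Section \ref{S:bochner} for the functions $y=y_\eta$ of Lemma \ref{L:approx}. The number $\av y=\int y^{m+1}$ tends to
$$A_1=\Lambda_k(X)^{1-k}>0,$$
and we have to show that $b_{k-1}A_1\geq1$.

Since $m\geq1$, the integrals $\int y^m$ and $\int y^{m-1}$ are bounded by H\"older's inequality. Hence
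$$\av\rho\leq\Big(\sup_{s>0}s\rho_\eta(s)\Big)\int y^{m-1}\longrightarrow0,$$
and $\av Q$ is bounded by \eqref{E:linear}. Along a sequence $\eta\to0$ we may thus assume that $\av1\to A$ and $\av Q\to A_2$, where $A_2\geq A_1>0$. The Cauchy--Schwarz inequality $\av Q^2\leq\av1\av{Q^2}$ and \eqref{E:Q} give $A_2^2\leq AA_2$. So $0<A_2\leq A$, and we can write
\begin{equation}\label{E:t}
A_2=\big(1-(m+1)t\big)A\qquad\text{with}\qquad0\leq t<\frac1{m+1}.
\end{equation}
Passing to the limit in \eqref{E:linear} and dividing by $k-1=m+1$, we obtain
\begin{equation}\label{E:A1}
\frac{n+k-1}{k-1}\,A_1=\Big(1-\frac{mt}2\Big)A.
\end{equation}

We now use $y$ as a test function for the exponent $k-1$. By \eqref{E:t} and \eqref{E:A1},
$$J_{k-1}(y)=\Big(1+\frac{2n}{k-1}\Big)\av y-\av P=2\,\frac{n+k-1}{k-1}\av y-\av Q\longrightarrow(1+t)A.$$
The induction hypothesis reads $J_{k-1}(y)\leq b_m^{1/m}\av1^{1+1/m}$. In the limit it gives
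$$b_mA\geq(1+t)^m\geq1+mt.$$
Multiplying \eqref{E:A1} by $b_m$ and recalling that $0\leq mt<1$, we conclude that
\begin{equation}\label{E:final}
b_{k-1}A_1=\Big(1-\frac{mt}2\Big)b_mA\geq\Big(1-\frac{mt}2\Big)(1+mt)=1+\frac{mt(1-mt)}2\geq1.
\end{equation}
This completes the induction.
\end{proof}

\section{Bounds for subsolutions and for Bergman kernels}\label{S:mean}

The inequalities of Theorem \ref{T:GN} share their extremal functions. They can therefore be iterated in the manner of Moser without any loss in the constants.

\begin{thm}\label{T:mean}
Let $u\in\Sub(X)$. Then the sequence
$$N_k(u)=\Big(b_k\int e^{ku}\Big)^{1/k},\qquad k=1,2,\ldots,$$
is non-increasing and converges to $e^{\sup u}$. In particular \eqref{E:mean} holds for every integer $k\geq1$. The sequence is constant for $u=\log y_a$ on $\p^n$.
\end{thm}
\begin{proof}
Suppose first that $u$ is smooth, and let $y=e^u$ and $k\geq2$. Then
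\begin{equation}\label{E:dirichlet}
\int y^{k-2}|\partial y|^2=\int e^{ku}|\partial u|^2=-\frac1k\int e^{ku}\Delta u\leq\frac nk\int e^{ku}.
\end{equation}
Hence $b_{k-1}J_k(y)\geq b_k\int e^{ku}=N_k(u)^k$. On the other hand $b_{k-1}J_k(y)\leq N_{k-1}(u)^k$ by Theorem \ref{T:GN}. Thus $N_k(u)\leq N_{k-1}(u)$.

In general \eqref{E:heat} gives $N_k(u_t)\leq N_{k-1}(u_t)\leq N_{k-1}(u)$, and we conclude by Fatou's lemma. The limit of the sequence is $e^{\sup u}$ because $b_k^{1/k}\to1$. The last assertion is \eqref{E:model}.
\end{proof}

Let $E$ be a holomorphic vector bundle of rank $r$ on $X$ with a smooth Hermitian metric $(\,,\,)$, Chern connection $\nabla$ and curvature $F_{i\bar j}$. Its \emph{mean curvature} is the Hermitian endomorphism $F_{i\bar i}$. For $\OO_{\p^n}(k)$ with its standard metric it is equal to $nk$. Where a holomorphic section $s$ does not vanish, one has
\begin{equation}\label{E:PL}
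(\log|s|^2)_{i\bar j}=-\frac{(F_{i\bar j}s,s)}{|s|^2}+\frac{(\nabla_is,\nabla_js)|s|^2-(\nabla_is,s)(s,\nabla_js)}{|s|^4},
\end{equation}
and the last term is a semipositive Hermitian form. If $(s_l)$ is an orthonormal basis of $H^0(X,E)$ in $L^2(\mu)$, the \emph{Bergman kernel} at $x\in X$ is the endomorphism
$$\Pi(x):E_x\to E_x,\qquad v\mapsto\sum_l\big(v,s_l(x)\big)\,s_l(x).$$

\begin{coro}\label{C:bergman}
Suppose that the mean curvature of $E$ is at most $nk\Id$, where $k\geq1$ is an integer. Then every $s\in H^0(X,E)$ satisfies $\sup|s|^2\leq b_k\int|s|^2$, and
$$\Pi(x)\leq\binom{n+k}{n}\Id\qquad\text{for every }x\in X.$$
In particular $h^0(X,E)\leq r\binom{n+k}{n}$.
\end{coro}
\begin{proof}
For $s\neq0$ the function $u=\frac1k\log|s|^2$ belongs to $\Sub(X)$, by \eqref{E:PL} and Lemma \ref{L:log}. So the first assertion is \eqref{E:mean}.

For a unit vector $v\in E_x$ let $s_v=\sum_l(v,s_l(x))s_l$. Both $\int|s_v|^2$ and $(s_v(x),v)$ are equal to $(\Pi(x)v,v)$. Therefore
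\begin{equation}\label{E:peak}
(\Pi(x)v,v)^2\leq|s_v(x)|^2\leq b_k\int|s_v|^2=b_k\,(\Pi(x)v,v),
\end{equation}
which proves the second assertion. The last one follows by integrating the trace of $\Pi$.
\end{proof}

\begin{rem}
Theorem \ref{T:mean} contains the two comparisons of \cite{Z} and \cite{LZ} recalled in the Introduction.

Fix $x\in X$ and $0<\epsilon<1$. Let $\chi$ be a smooth, concave, non-decreasing function on $[0,\infty)$, with $\chi(s)=s$ near $0$, which is constant outside a sufficiently small interval. Then $u=-(1-\epsilon)\chi(d(x,\cdot)^2/2)$ belongs to $\Sub(X)$, and $\int e^{ku}dV\sim\big(2\pi/((1-\epsilon)k)\big)^n$ as $k\to\infty$. Since $b_k\sim k^n/n!$, inequality \eqref{E:mean} gives $\Vol(X)\leq(2\pi)^n/n!$.

Next, if one only assumes $\Delta u\geq-n(1+\epsilon)$, the right hand side of \eqref{E:dirichlet} is multiplied by $1+\epsilon$. The same proof then gives \eqref{E:mean} with the additional factor
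$$\prod_{j>k}\Big(1-\frac{n\epsilon}{n+j}\Big)^{-k/j},$$
which tends to $1$ as $\epsilon\to0$. By \cite{Li}, a K-semistable Fano manifold $Y$ carries, for every $\epsilon>0$, a K\"ahler form $\omega\in2\pi c_1(Y)$ with $\Ric(\omega)\geq\omega/(1+\epsilon)$. Rescale the metric so that \eqref{E:Ric} holds. Then $-lK_Y$ has a metric of mean curvature $nk(1+\epsilon)$ with $k=l(n+1)$, and we obtain $h^0(Y,-lK_Y)\leq h^0(\p^n,-lK_{\p^n})$ for all $l\geq1$.
\end{rem}

One might expect Theorem \ref{T:mean} to come from a comparison between the superlevel sets of $u-\sup u$ and those of $\log y_a$. Such a comparison would imply \eqref{E:mean} for every real $k>0$, with $b_k=\prod_{j=1}^n(1+k/j)$. The next example shows that there is none in the class $\Sub(X)$.

\begin{ex}\label{Ex:product}
Let $n\geq2$ and $h_n=1+\frac12+\cdots+\frac1n$. If \eqref{E:mean} held for a sequence of real exponents tending to $0$, we would get
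\begin{equation}\label{E:false}
\sup u\leq\int u+h_n.
\end{equation}
Let $X=(\p^1)^n$, each factor having Gauss curvature $n+1$. Fix $x\in X$ and put
$$u=n\int_0^\infty\big(1-\Vol(X)\,p_t(x,\cdot)\big)\,dt.$$
Then $\int u=0$ and $\Delta u+n$ is a positive multiple of the Dirac mass at $x$, so that $u\in\Sub(X)$. Let $x'$ be antipodal to $x$ in every factor and let $q=e^{-(n+1)t}$. The expansion in spherical harmonics and Jacobi's identity give
$$\Vol(X)\,p_t(x,x')=\Big(\sum_{l\geq0}(-1)^l(2l+1)q^{l(l+1)/2}\Big)^n=\prod_{j\geq1}(1-q^j)^{3n}\leq(1-q)^{3n}.$$
Consequently
$$u(x')\geq\frac n{n+1}\int_0^1\frac{1-(1-q)^{3n}}q\,dq=\frac n{n+1}\,h_{3n}.$$
For $n\geq2$ we have $h_{3n}-h_n\geq\frac{19}{20}>\frac34\geq h_n/n$. Hence $u(x')>h_n$, which contradicts \eqref{E:false}. Thus \eqref{E:mean} fails on $X$ for all sufficiently small $k>0$.
\end{ex}

\section{Classification of the extremal cases}\label{S:class}

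We begin with the mean value inequality, from which the other cases will follow.

\begin{thm}\label{T:rigidmean}
Let $u\in\Sub(X)$. The following conditions are equivalent:
\begin{enumerate}
\item[(a)] equality holds in \eqref{E:mean} for some integer $k\geq1$;
\item[(b)] $X=\p^n$ and $u=\log y_a+c$ for some $a\in\p^n$ and some $c\in\mathbb R$.
\end{enumerate}
\end{thm}
\begin{proof}
We already know that (b) implies (a). Assume (a) and normalize $\sup u=0$. By Theorem \ref{T:mean} we have $b_j\int e^{ju}=1$ for every integer $j\geq k$.

Let $t=1/j$ and let $x$ be a maximum point of $u_t$, so that $ju_t(x)\geq-n$ by \eqref{E:heat}. Jensen's inequality for the probability measure $p_t(x,\cdot)\,dV$, together with \eqref{E:entropy}, gives
$$\frac{\Vol(X)}{b_j}=\int_Xe^{ju}dV\geq\exp\Big(ju_t(x)-\int_Xp_t\log p_t\,dV\Big)\geq(1+o(1))\Big(\frac{2\pi}j\Big)^n.$$
Letting $j\to\infty$ we find $\Vol(X)\geq(2\pi)^n/n!$. Thus $X=\p^n$ by Theorem \ref{T:zhang}.

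Let $a$ be a maximum point of $u$, and let $\bar u$ be the average of $u$ under the group of holomorphic isometries fixing $a$. On the chart $\{y_a>0\}$ the function $\bar u-\log y_a$ is subharmonic, it is constant on the geodesic spheres centered at $a$, and it vanishes at $a$. By the maximum principle it is non-negative. Jensen's inequality now gives
$$\frac1{b_k}=\int e^{ku}\geq\int e^{k\bar u}\geq\int y_a^k=\frac1{b_k}.$$
Hence $u=\bar u=\log y_a$ almost everywhere, and (b) follows.
\end{proof}

\begin{thm}\label{T:rigidGN}
If $\Lambda_k(X)=\Lambda_k(\p^n)$ for some integer $k\geq3$, then $X=\p^n$.
\end{thm}
\begin{proof}
We keep the notation of the proof of Theorem \ref{T:GN}. The hypothesis means that $b_{k-1}A_1=1$, so $t=0$ by \eqref{E:final}. Then $A_2=A$, and \eqref{E:Q} gives
$$\av{(Q-1)^2}\leq\av1-\av Q+\frac2m\av\rho\longrightarrow0.$$
Pass to a subsequence along which $y_\eta$ converges to a function $y$ as in Lemma \ref{L:approx}. Then $b_{k-1}\int y^{k-1}=1$, and on the set $\{y>0\}$ we have
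$$P=1-y\qquad\text{and}\qquad\Delta y+\frac m2P=\frac k2-\lambda y.$$
It follows that $\Delta y=1-(n+1)y$ and $\Delta\log y=(\Delta y-P)/y=-n$ on this set. By Lemma \ref{L:log}, the function $u=\log y$ belongs to $\Sub(X)$. At a maximum point of $y$ we have $P=0$, hence $\sup y=1$. Thus $u$ gives equality in \eqref{E:mean} for the exponent $k-1$, and Theorem \ref{T:rigidmean} applies.
\end{proof}

\begin{coro}\label{C:rigidE}
Let $E$ be as in Corollary \ref{C:bergman}. Then:
\begin{enumerate}
\item if $b_k$ is an eigenvalue of $\Pi(x)$ for some $x\in X$, then $X=\p^n$;
\item if $h^0(X,E)=r\,b_k$, then $X=\p^n$ and $E$ is isomorphic to $\OO_{\p^n}(k)^{\oplus r}$ as a Hermitian holomorphic bundle.
\end{enumerate}
\end{coro}
\begin{proof}
Let $v$ be a unit eigenvector of $\Pi(x)$ with eigenvalue $b_k$. Then equality holds throughout \eqref{E:peak}. So $\frac1k\log|s_v|^2$ gives equality in \eqref{E:mean} and attains its maximum at $x$. By Theorem \ref{T:rigidmean} we have $X=\p^n$, and $|s_v|^2$ is a constant multiple of $y_x^k$. This proves (1).

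In case (2) we have $\Pi=b_k\Id$ everywhere, so the preceding conclusion holds for all $x$ and all unit vectors $v\in E_x$. The sections $s_l$ being holomorphic, the identity $\nabla_i\Pi=0$ reads $\sum_l(v,s_l(x))\nabla_is_l(x)=0$, that is $\nabla_is_v(x)=0$. Formula \eqref{E:PL} at the point $x$ then gives $(F_{i\bar j}v,v)=k\,\delta_{ij}$. Hence the Hermitian bundle $E\otimes\OO_{\p^n}(-k)$ is flat. It is trivial because $\p^n$ is simply connected.
\end{proof}

\begin{rem}
Theorem \ref{T:rigidGN} is false for $k=2$, since equality in \eqref{E:lich} is attained by the constants on every $X$.

The integrality of $k$ enters the proof of Theorem \ref{T:GN} only through the starting point of the induction: the step from $k-1$ to $k$ is valid for every real $k\geq3$. If \eqref{E:GN} were known for $2<k<3$, it would follow for all real $k\geq2$, and \eqref{E:mean} would follow for all real $k\geq1$. We have not been able to prove this. In view of Example \ref{Ex:product}, we leave the following question open:
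\begin{quote}
\emph{For which real $k>0$ does \eqref{E:mean} hold for every $u\in\Sub(X)$, on every compact K\"ahler manifold with $\Ric\geq(n+1)g$?}
\end{quote}
\end{rem}

\end{document}
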